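\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{property}[lemma]{Property}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\gN}{\mathfrak N}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sA}{\mathsf A}
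\newcommand{\sG}{\mathsf G}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\T}{\mathsf T}
\newcommand{\sh}{\mathsf h}
\newcommand{\bA}{\mathbf A}
\newcommand{\wt}{\widetilde}
\newcommand{\ctp}{\widehat{\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Smooth transfer for orthogonal groups]{Smooth Transfer for the Orthogonal Gan--Gross--Prasad Trace Formula\\(the Archimedean case)}
\author{Claude}
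\date{Autonomous unpublished manuscript}

\begin{abstract}
Mao and Wan proposed a comparison of relative trace formulas for the Gan--Gross--Prasad conjecture for $\SO(2n+1)\times\SO(2n)$. We prove that smooth transfer for this comparison exists over $\R$ and over $\C$, in every rank and in both directions. It exists for all Schwartz test functions, and not only for a dense subspace of them.

The main new tool is a partition of unity in an algebra of invariant differential operators. It allows us to compare the topologies of the two spaces of orbital integrals without analyzing any singular orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be $\R$ or $\C$, with its normalized absolute value, its Hilbert symbol $(\cdot,\cdot)$ and a non-trivial unitary additive character $\psi$. Let $G_n:=\GL_n(F)$ and let $\wt G_n$ be its metaplectic double cover, which is split if $F=\C$. The group $G_n$ acts on $\wt G_n$ by
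$$\T_h\wt C:=(\det C,\det h)\,\wt h^{-1}\wt C\,\wt h.$$
Let $\theta_{2n}$ be the exceptional representation of $\wt G_{2n}$ and let $\ell_n$ be its Shalika functional with respect to $\psi$ (see \S\ref{SubExc}). For $\xi\in\theta_{2n}$ and $\wt C\in\wt G_n$ put
$$\cB^\psi_\xi(\wt C):=|\det C|^{-(2n-1)/4}\,\ell_n\big((\wt C\oplus 1_n)\xi\big).$$

Write $F^n$ for column vectors and $F_n$ for row vectors, and let
$$Z:=\{(A,B,v,r)\in M_n(F)^2\times F^n\times F_n \mid A-B+vr=1\}.$$
The invariants of a point of $Z$ are $p(T):=\det(T-A)$ and $p^*(T):=\det(T-B-1)$. Let $\sQ$ be the space of pairs of monic polynomials of degree $n$. Let $\sQ^\reg$ consist of the coprime pairs with $p(0)p^*(1)\neq0$. We define a map
$\Omega:\theta_{2n}\ctp\theta_{2n}\ctp\Sc(F^n\times F_n)\to C^\infty(\sQ^\reg)$ by
$$\Omega(\xi^+\otimes\xi^-\otimes\phi)(p,p^*):=\int_{G_n}\cB^\psi_{\xi^+}(\T_h\wt A)\,\cB^{\bar\psi}_{\xi^-}(\T_h\wt B)\,\phi(h^{-1}v,rh)\,dh.$$
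Here $(A,B,v,r)$ is the unique point with the given invariants such that $v,Av,\dots,A^{n-1}v$ is the standard basis. The lifts $\wt A,\wt B$ are chosen continuously on the set $p(0)p^*(1)\ne0$, whose components are convex when $F=\R$. This choice plays the role of the transfer factor.

On the other side, let $W$ run over the isometry classes of non-degenerate quadratic spaces of dimension $2n$. Let $V:=W\oplus Fe$, where $\langle e,e\rangle=1$. For $g\in\SO(V)$ put $a:=(2+g+g^{-1})/4$, and define $(p,p^*)\in\sQ$ by
$$\det(T-a)=(T-1)p(T)^2,\qquad \langle e,(T-a)^{-1}e\rangle=\frac{p^*(T)}{(T-1)p(T)}.$$
Every point of $\sQ^\reg$ comes from a unique $W$ and a unique $\Or(W)$-conjugacy class of $g$. We define a map $\Omega:\bigoplus_W\Sc(\SO(V))\to C^\infty(\sQ^\reg)$ by
$$\Omega(\Psi)(p,p^*):=\int_{\Or(W)}\Psi_W(h^{-1}gh)\,dh.$$

Test functions $\Phi$ and $\Psi$ are said to \emph{match} if $\Omega(\Phi)=\Omega(\Psi)$. Our main result is the following.

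\begin{introthm}\label{Main}
Let $F$ be $\R$ or $\C$ and let $n\geq1$. Every $\Phi\in\theta_{2n}\ctp\theta_{2n}\ctp\Sc(F^n\times F_n)$ matches some $\Psi\in\bigoplus_W\Sc(\SO(W\oplus Fe))$, and every $\Psi$ matches some $\Phi$. The two quotient topologies on the common space of orbital integrals coincide.
\end{introthm}

We also prove the analogous statement for $\so(W)\times W$ in every dimension (Theorem \ref{LieMain}).

These integrals are the regular geometric terms of the two relative trace formulas that Mao and Wan \cite{MW} introduced in order to attack the Gan--Gross--Prasad conjecture \cite{GGP} for orthogonal groups. They prove the fundamental lemma. The first item on their list of remaining steps \cite[\S1.4]{MW} is the $p$-adic smooth transfer conjecture together with its Archimedean analog. Theorem \ref{Main} gives the Archimedean analog. Complex places are a real issue here, since the comparison has no split places.

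For Kloosterman integrals, smooth transfer is due to Jacquet \cite{Jac} over $p$-adic fields and to Aizenbud and Gourevitch \cite{AG} over $\R$. For the Jacquet--Rallis comparison, which is the unitary counterpart of ours, the $p$-adic case is due to Zhang \cite{Zha}. Over $\R$, Xue \cite{Xue} proved that a dense subspace of functions can be transferred. See \cite{MSY} for recent work in rank two.

\subsection{A sketch of the proof}
We split the spectrum of $A$ into two parts and apply a Cayley transform to each of them. This reduces Theorem \ref{Main} to two Lie algebra statements, one for $\dim W$ even and one for $\dim W$ odd.

In the Lie algebra setting two copies of the metaplectic $\SL_2$ act on each side. We show that they preserve matching. So do the operators of multiplication by $\psi(P)$, where $P$ is an invariant polynomial. Let $\Delta$ be the equation of the non-regular locus. The Key Lemma provides a \emph{compact} family $U(t)$ of products of these operators with the following property. For every $k$ there are finitely many points $t_j$ and invariant differential operators $b_j$ such that
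\begin{equation}\label{IntroKey}
1=\sum_jU(t_j)\,\Delta^k\,U(t_j)^{-1}\,b_j
\end{equation}
on both spaces of orbital integrals. Multiplication by a high power of $\Delta$ hides the singular orbits from any given seminorm. Since the family $U(t)$ does not depend on $k$, it follows that the two spaces induce the same topology on their intersection, and that the intersection is dense in both. Hence they are equal.

The two Lie algebra models, the splitting of the spectrum, the descent between the models and the Fourier--Jacobi description of $\theta_{2n}$ are Archimedean versions of constructions in \cite{MW}. The use of Fourier transforms and of the Weil representation goes back to \cite{Jac,Zha,BP}, and the induction in \S\ref{SubFirst} is modeled on \cite{Zha}.

\subsection{The spaces of functions considered}
Schwartz functions are understood in the sense of \cite{AGS}, and representations are smooth Fr\'echet representations of moderate growth. In the trace formula the vector $\xi^+\otimes\xi^-\otimes\phi$ is also acted on by a test function on $G_{2n}$. This is why we use the completed tensor product.

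The local theory in \cite{MW} is set up over $p$-adic fields. We fix the Archimedean transfer factor by the continuity condition above, and we do not compare it with the explicit signs used there. The theorem holds for every choice of continuous lifts and of Haar measures. We treat neither singular orbital integrals nor the $p$-adic conjecture.

\subsection{Difficulties in the Archimedean case}
A vanishing theorem for invariant distributions shows only that the transferable functions are dense. In \cite{AG} the closure is removed by a Borel-type construction, which works because the problematic set lies in a linear subspace. It is suggested there that this is an instance of a general phenomenon.

In our case the problematic set is a singular cone. Moreover, the test functions on the linear side are themselves singular along $\det A\det B=0$. The identity (\ref{IntroKey}) removes the closure in a different way. It is algebraic, so we can prove it on the orthogonal side and then use it on both sides.

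Its proof rests on an estimate for weights, Proposition \ref{Weight}. This is a variant of the vanishing theorem of McGerty and Nevins \cite{MN}. We prove it directly, moving between weights by Koszul complexes as in \cite{SV}. Ruling out ideals by means of $\mathfrak{sl}_2$-weights is an idea familiar from the work of Harish-Chandra and from \cite{LS}.

\subsection{Contents of the paper}
In \S\ref{SecPrel} we collect facts about Schwartz functions, the Weil representation and $\theta_{2n}$. In \S\ref{SecMain} we introduce the Lie algebra models, state the main ingredients and deduce Theorem \ref{Main} from them. In \S\ref{SecWeil} we prove that the Weil representations preserve matching. In \S\ref{SecKey} we prove the Key Lemma. In Appendix \ref{App} we prove the properties of $\theta_{2n}$ that we use.

\section{Preliminaries}\label{SecPrel}

\subsection{General notation}\label{SubGen}
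\begin{itemize}
\item Groups act on spaces from the right, and $(h\Phi)(z):=\Phi(zh)$.
\item The image of a Fr\'echet space carries the quotient topology. By the closed graph theorem, an inclusion between two such spaces of functions is automatically continuous.
\item A function on a double cover is \emph{genuine} if it is odd under the deck transformation.
\item We use the block compatible covers of \cite[\S2.2]{MW}, and the following facts, which are established there for all local fields of characteristic zero. Block embeddings lift to homomorphisms $\wt C\mapsto\wt C\oplus1$ and $\wt C\mapsto1\oplus\wt C$. Unipotent subgroups have canonical lifts, which we use without comment. The map $\T_h$ is an automorphism that respects canonical lifts, and
\begin{gather*}
\T_{h_1\oplus h_2}(\wt C\oplus1)=\T_{h_1}\wt C\oplus1,\qquad \T_{h_1\oplus h_2}(1\oplus\wt C)=1\oplus\T_{h_2}\wt C,\\
\T_t\wt C=(\det C,t)\wt C\quad(t\in F^\times),\qquad \wt d_h^{-1}(\wt C\oplus1_n)\wt d_h=\T_h\wt C\oplus1_n,
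\end{gather*}
where $d_h:=h\oplus h$.
\end{itemize}

\subsection{Schwartz functions on Nash manifolds}

\begin{property}[see \cite{AGS} and {\cite[\S2]{AG}}]\label{Sch}
Let $Y$ be a Nash manifold.
\begin{enumerate}
\item For an open Nash submanifold $U$, the space $\Sc(U)$ consists of the functions in $\Sc(Y)$ that are flat on $Y-U$. If $Y=\bigcup U_i$ is a finite open cover then $\Sc(Y)=\sum\Sc(U_i)$.
\item Restriction to a closed Nash submanifold is onto. So is integration along the fibers of a surjective Nash submersion.
\item $\Sc(Y)$ is a nuclear Fr\'echet space and $\Sc(Y\times Y')=\Sc(Y)\ctp\Sc(Y')$. The completed tensor product of nuclear Fr\'echet spaces preserves surjections and injections.
\end{enumerate}
\end{property}

Suppose that $Y=Y'\times_{H'}H$, where $H'\subset H$ are reductive groups. Applying (2) to the two projections of $Y'\times H$, we see that the $H$-orbital integrals of $\Sc(Y)$ are the same as the $H'$-orbital integrals of $\Sc(Y')$. We call this \emph{induction of orbital integrals}. We will also need an explicit form of it.

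\begin{lemma}\label{Aver}
Let a reductive group $H$ act linearly on a real vector space, and let $y$ be a point with closed orbit. Let $\cE$ be a representation of $H$ on which the polynomials on this space act continuously and equivariantly. Let $\res$ be a continuous linear map from $\cE$ to a Fr\'echet space such that $\res(P\Phi)=P(y)\res(\Phi)$. Then, for a suitable measurable section $\sigma:H_y\backslash H\to H$, the integral
$$\Phi^y:=\int_{H_y\backslash H}\res(\sigma(y')\Phi)\,dy'$$
converges absolutely and is continuous in $\Phi$.
\end{lemma}
\begin{proof}
Choose a semi-algebraic section of minimal norm. Its norm is a locally bounded semi-algebraic function on the closed set $yH$, so it has polynomial growth. Now use moderate growth and the identity $\res(hP\Phi)=P(yh)\res(h\Phi)$ with $P=(1+\|\cdot\|^2)^N$.
\end{proof}

In the applications $\res$ is restriction to the fiber over $y$. By Fubini's theorem, the $H$-orbital integrals of $\Phi$ at the points of this fiber are the $H_y$-orbital integrals of $\Phi^y$.

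\subsection{The Weil representation}
Let $\sG$ be the universal cover of $\SL_2(F)$. For a non-degenerate quadratic form $Q$ on a space $E$, let $\omega_Q$ be the Weil representation of $\sG$ on $\Sc(E)$ in which $\smat1b01$ acts by $\psi(bQ)$. It commutes with $\Or(Q)$ and takes orthogonal sums to tensor products. The Lie algebra acts through $Q$, the Laplacian of $Q$, and the Euler operator shifted by $\frac12\dim E$. For $Q=xy$ it is the partial Fourier transform of the linear action on $\Sc(F^2)$.

Let $K$ be $\R$ or $\C$. Let $L$ be a quadratic \'etale $K$-algebra, let $\eta$ be the corresponding character of $K^\times$, and let $\delta\in K^\times$. For $\phi\in\Sc(K^2)$ and $f\in\Sc(L)$ define functions on $\delta N(L^\times)$ by
$$J\phi(\nu):=\int_{K^\times}\eta(t)\phi(t^{-1},\nu t)\,d^\times t,\qquad J'f(\delta w\bar w):=\int_{u\bar u=1}f(uw)\,du.$$

\begin{prop}[{\cite[\S\S1, 5, 6]{JL}}]\label{RankOne}
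There is a nuclear Fr\'echet space of smooth functions on $\delta N(L^\times)$, with an action of $\SL_2(K)$, such that $J$ and $J'$ are continuous equivariant maps into it from $\omega_{xy}$ and from $\omega_{\delta w\bar w}$.
\end{prop}

Indeed, after multiplication by $|\nu|^{1/2}$ these are the two classical constructions of the Kirillov model of the irreducible representation $\pi(1,\eta)$ of $\GL_2(K)$. If $\eta\ne1$, the functions supported on either half-line form an $\SL_2(K)$-stable direct summand.

\subsection{The exceptional representation}\label{SubExc}
For even $N$, the preimage of the diagonal torus in $\wt G_N$ has a unique irreducible genuine representation $\tau_N$ that is trivial on the identity component. The representation $\theta_N$ is the image of the standard intertwining operator $\operatorname{Ind}(\tau_N\delta_B^{1/4})\to\operatorname{Ind}(\tau_N\delta_B^{-1/4})$ between normalized principal series. It is irreducible \cite{KP}. We put $\theta_0:=\C$.

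Let $e_1,\dots,e_n,f_1,\dots,f_n$ be the standard basis of $F^{2n}$. In $F^{2n+2}$ the indices will run from $0$ to $n$. Put $u(X):=\smat1X01$ for $X\in M_n(F)$. Let $\sG^{(i)}$ be the copy of $\sG$ that acts through $\SL_2$ of the plane $\langle e_i,f_i\rangle$.

\begin{prop}\label{Theta}
There are non-zero continuous functionals $\ell_n$ on $\theta_{2n}$ with the following properties.
\begin{enumerate}
\item $\ell_n\circ u(X)=\psi(\tr X)\ell_n$, and $\ell_n\circ\wt d_h=\beta(\wt d_h)\ell_n$ for a locally constant character $\beta$.
\item The restriction of $\theta_2$ to $\sG$ is the direct sum, over $\epsilon\in F^\times/F^{\times2}$, of the even parts of $\omega_{\epsilon x^2}$. The components of $\xi$ are the functions $x\mapsto\cB_\xi(\wt{\epsilon x^2})$, for a continuous lift of $\epsilon F^{\times 2}$.
\item There is a continuous surjection $\xi\mapsto\xi^\flat$ from $\theta_{2n+2}$ to $\theta_{2n}\ctp\Sc(F^n\times F_n)$ such that
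$$\cB_\xi\left(\mat10x1(1\oplus\wt C)\mat1y01\right)=\cB_{\xi^\flat(x,y)}(\wt C).$$
For $1\le i\le n$ it is $\sG^{(i)}$-equivariant, where $\sG^{(i)}$ acts on the target by $\theta_{2n}\otimes\omega_{y_ix_i}$.
\end{enumerate}
\end{prop}

For the proof see Appendix \ref{App}. A functional as in (1) is called a Shalika functional. For its uniqueness, which we do not use, see \cite{FK}. From (1) and \S\ref{SubGen} we get
\begin{equation}\label{Kir}
\begin{gathered}
\cB_{u(X)\xi}(\wt C)=\psi(\tr CX)\cB_\xi(\wt C),\qquad \cB_{\wt d_h\xi}(\wt C)=\beta(\wt d_h)\cB_\xi(\T_h\wt C),\\
\cB_{(\wt g\oplus1)\xi}(\wt C)=|\det g|^{(2n-1)/4}\cB_\xi(\wt C\wt g).
\end{gathered}
\end{equation}

\begin{notation}
Let $A:Y\to M_n(F)$ be a Nash map. Let $\wt Y$ be the set of pairs $(y,\wt A)$ such that $A(y)$ is invertible and $\wt A$ lifts it. Denote by $\cK(Y;A)$ the space of functions $(y,\wt A)\mapsto\cB_{\xi(y)}(\wt A)$, where $\xi\in\Sc(Y)\ctp\theta_{2n}$. For two Nash maps $A,B$, possibly of different sizes, define $\cK(Y;A,B)$ in the same way, using $\cB^\psi\otimes\cB^{\bar\psi}$.
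\end{notation}

These spaces inherit from Property \ref{Sch} the statements about open covers and closed submanifolds. They also inherit the statement about submersions, when the matrices are pulled back from the target.

\begin{lemma}\label{Moves}
\leavevmode
\begin{enumerate}
\item The space $\cK(Y;A)$ does not change if $\wt A$ is replaced by $1\oplus\wt A$, $\wt A\oplus1$, $\T_h\wt A$ or $\wt g_1\wt A\wt g_2$. Here $h,g_1,g_2:Y\to G_n$ are Nash maps and the $\wt g_i$ are continuous lifts.
\item If $A$ is everywhere invertible, then $\cK(Y;A)$ is the space of genuine Schwartz functions on $\wt Y$.
\item If $Y=M_n(F)\times Y'$ and $A$ is the projection, then $\cK(Y;A)$ is the image of $\theta_{2n}\ctp\Sc(Y')$.
\end{enumerate}
The same holds for each of the two matrices in $\cK(Y;A,B)$.
\end{lemma}
\begin{proof}
(1) By (\ref{Kir}), right translations and the maps $\T_h$ are realized, up to scalars, by elements of $\wt G_{2n}$. Taking $h=-1$ we get multiplication by $(\det A,-1)$. Combining these we get left translations. A lifted Nash family of group elements acts on $\Sc(Y)\ctp\theta_{2n}$ by an automorphism, because $\theta_{2n}$ is smooth and of moderate growth. The case $1\oplus\wt A$ follows from Proposition \ref{Theta}(3), since $\xi\mapsto\xi^\flat(0,0)$ is onto. Finally, $\wt A\oplus1$ is conjugate to $1\oplus\wt A$ up to a power of $(\det A,-1)$.

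(2) On the members of a finite open Nash cover, $A$ has a continuous lift. By (1) we can replace it there by the empty matrix.

(3) The map $f\otimes\xi\mapsto\int\widehat f(X)u(X)\xi\,dX$ from $\Sc(M_n(F))\ctp\theta_{2n}$ to $\theta_{2n}$ is continuous, and it is onto by \cite{DM}. By (\ref{Kir}), the function attached to the image of $f\otimes\xi$ is $f\cB_\xi$.
\end{proof}

Regular orbits in $Z$ are closed, and $A,B$ are invertible near them. Hence, by (2), the integrals in the introduction converge and depend smoothly on the invariants.

\section{Proof of the main result}\label{SecMain}

\subsection{Notation}\label{SubNot}
Let $m\geq0$, and put $n:=\lfloor m/2\rfloor$.
\begin{itemize}
\item Let $\sA=\sA_m\cong F^m$ be the space of tuples $(p;q_0,\dots,q_{m-n-1})$, where $p$ is a monic polynomial of degree $n$. Extend the sequence $q_i$ by the linear recurrence with characteristic polynomial $T^{m-2n}p(T)$. Put
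$$\Delta=\Delta_m:=\det(q_{i+j})_{0\le i,j<m-n}\cdot\det(q_{i+j+1})_{0\le i,j<n},\qquad\sA^\reg:=\{\Delta\ne0\}.$$

\item \emph{The orthogonal model.} Let $W$ run over the quadratic spaces of dimension $m$. The invariants of $(X,w)\in\so(W)\times W$ are given by
$$\det(t-X)=t^{m-2n}p(t^2),\qquad q_i=\langle w,X^{2i}w\rangle.$$
The test space is $\bigoplus_W\Sc(\so(W)\times W)$. The two factors of $\sG^2$ act on it by the Weil representations of $\frac12\tr X^2$ and of $\langle w,w\rangle$.

\item \emph{The linear model for $m=2n$.} Let $Y_m:=\{(A,v,r)\}=M_n(F)\times F^n\times F_n$, and put
$$\bA:=A,\qquad p:=\det(T-A),\qquad q_i:=rA^iv.$$
The test space is $\cE_m:=\theta_{2n}\ctp\Sc(F^n\times F_n)$. The second factor of $\sG^2$ acts by $\omega_{rv}$.

\item \emph{The linear model for $m=2n+1$.} Let $Y_m:=M_{n+1}(F)$, and put
$$\bA=\mat drvA,\qquad p:=\det(T-A),\qquad q_0:=d,\qquad q_i:=rA^{i-1}v\quad(i\geq1).$$
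The test space is $\cE_m:=\theta_{2n+2}$. The second factor of $\sG^2$ acts as $\sG^{(0)}$.

\item In both linear models the first factor of $\sG^2$ acts diagonally through $\sG^{(1)}\times\dots\times\sG^{(n)}$. A vector $\Phi\in\cE_m$ defines a function on $\wt Y_m$ by means of $\cB(\wt\bA)$. By Lemma \ref{Moves}(3) these functions form the space $\cK(Y_m;\bA)$.

\item The group $G_n$ acts on $Y_m$ by $(A,v,r)\mapsto(h^{-1}Ah,h^{-1}v,rh)$, and on $\wt\bA$ by $\T_h$ or $\T_{1\oplus h}$. By (\ref{Kir}) this comes from an action on $\cE_m$. That action commutes with $\sG^2$, because $\sG^2$ is connected and the corresponding matrices commute.
\end{itemize}

Up to a sign that depends only on $m$, the Gram determinant of $w,Xw,\dots,X^{m-1}w$ is $\Delta$. Over a regular point, therefore, $W=F[t]/(t^{m-2n}p(t^2))$ with $X=t$ and $w=1$, and the form is determined by the $q_i$. So every regular point comes from a unique $W$ and a unique free $\Or(W)$-orbit. Let $\Omega(\Psi)\in C^\infty(\sA^\reg)$ be the integral of $\Psi$ over this orbit.

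In the linear models, the locus where $v$ is cyclic for $A$ is isomorphic to $\sA\times G_n$. The section is given by the points where $v,Av,\dots,A^{n-1}v$ is the standard basis. Multiplying matrices we find
$$\Delta=\det(rA^{i+j}v)_{0\le i,j<n}^2\cdot\det\bA.$$
Thus $v$ is cyclic and $\bA$ is invertible over $\sA^\reg$. Also, for $F=\R$,
\begin{equation}\label{SignW}
\text{the sign of $\det\bA$ at a regular point is determined by $W$.}
\end{equation}
Write $p=\sum c_iT^i$. Up to sign, $\det\bA$ is $c_0$ for even $m$, and $c_0q_0+\dots+c_{n-1}q_{n-1}+q_n$ for odd $m$. So for $F=\R$ the components of $\{\det\bA\neq0\}\subset\sA$ are contractible, and they are distinguished by the sign of $\det\bA$. For either $F$, we lift the section continuously to $\wt Y_m$ over $\{\det\bA\neq0\}$. We let $\Omega(\Phi)\in C^\infty(\sA^\reg)$ be the integral of $\Phi$ over the $G_n$-orbit of the lifted point.

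Let $I^o_m$ and $I^l_m$ be the images of $\Omega$ in the orthogonal and the linear model. The Lie algebra version of Theorem \ref{Main} is

\begin{thm}\label{LieMain}
$I^o_m=I^l_m$ for all $m$. In particular $I^l_m$ does not depend on $\psi$.
\end{thm}

\subsection{Main ingredients}

\subsubsection{The regular set}
Let $\cT$ be the space of smooth functions on $F$ that are bounded together with all their derivatives. Let $\|\cdot\|_d$ be the $C^d$ norm. Let $\cT_0\subset\cT$ consist of the functions that are flat at $0$.

\begin{prop}\label{Reg}
Let $I$ be $I^o_m$ or $I^l_m$.
\begin{enumerate}
\item Tempered smooth functions on $\sA$ act continuously on $I$. For a polynomial $P:\sA\to F$, the operators $\psi(tP)$ with $t\in[0,1]$ are equicontinuous.
\item $\Sc(\sA^\reg)\subset I$.
\item The map $(u,\phi)\mapsto u(\Delta)\phi$ is continuous from $\cT\times I$ to $I$, and from $\cT_0\times I$ to $\Sc(\sA^\reg)$.
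\end{enumerate}
\end{prop}
\begin{proof}
The space $I$ is a quotient of $\bigoplus_W\Sc(\so(W)\times W)$ or of $\Sc(Y_m)\ctp\theta$, and functions on $\sA$ act on the Schwartz factor. This gives (1) and the first half of (3). For $u\in\cT_0$, multiplication by $u(\Delta)$ maps the Schwartz factor into the Schwartz space of the regular set. By Lemma \ref{Moves}(2) and Property \ref{Sch}(2), the orbital integrals of test functions on the regular set form exactly $\Sc(\sA^\reg)$. This gives the rest.
\end{proof}

\subsubsection{Compatibility with the Weil representations}

\begin{thm}\label{Compat}
If $\Omega(\Phi)=\Omega(\Psi)$, then $\Omega(g\Phi)=\Omega(g\Psi)$ for all $g\in\sG^2$.
\end{thm}
For the proof see \S\ref{SecWeil}.

\subsubsection{Key Lemma}
Let $\cD$ be the algebra of polynomial differential operators on $\so(\C^m)\times\C^m$, and let $G:=\Or_m(\C)$. The algebra $\cD^G$ acts on invariant polynomials. Let $\fA=\fA_m$ be its image in the algebra of differential operators on $\sA_m$. For $F=\C$ we view these as holomorphic operators. An invariant operator commutes with integration over the group, so $\fA$ acts continuously on $I^o_m$.

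Let $\mathfrak s\subset\fA$ be the image of $\mathfrak{sl}_2(\C)^2$ under the two Weil representations. It does not depend on $W$. The action of $\ad\mathfrak s$ on $\fA$ is locally finite, and it integrates to an action $\Ad$ of $\sG^2$. For a polynomial $P:\sA\to F$, the derivation $\ad P$ is locally nilpotent. Conjugation by $\psi(tP)$ acts on $\fA$ as $\exp(\varkappa t\ad P)$, where $\varkappa\ne0$ depends only on $\psi$.

\begin{lemma}[Key Lemma]\label{Key}
The algebra $\fA$ is generated by $\mathfrak s$ and the polynomials. Moreover, there are $g_1,\dots,g_L\in\sG^2$ and polynomials $P_1,\dots,P_L$ on $\sA$ with real coefficients that have the following property. Put $a_i:=\Ad(g_i)P_i$ and
$$\alpha_t:=\exp(\varkappa t_1\ad a_1)\circ\dots\circ\exp(\varkappa t_L\ad a_L).$$
Then for every $k$ there are finitely many $t^j\in[0,1]^L$ and $b_j\in\fA$ such that
$$1=\sum_j\alpha_{t^j}(\Delta^k)\,b_j.$$
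\end{lemma}
For the proof see \S\ref{SecKey}.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{LieMain}]
Put $I_\cap:=I^o_m\cap I^l_m$. It contains $\Sc(\sA^\reg)$.

\emph{Step 1. The common operators.}
By Theorem \ref{Compat} with $\Phi=0$ or $\Psi=0$, the actions of $\sG^2$ descend to smooth actions on $I^o_m$ and $I^l_m$. By the same theorem they preserve $I_\cap$ and agree on it.

We claim that an element $y$ of the Lie algebra of $\sG^2$ acts on $I^l_m$ by the same differential operator as on $I^o_m$. The entries of $\bA$ act on $\cE_m$ through the Lie algebra $\mathfrak u$ of the group $\{u(X)\}$, and $(\ad\mathfrak u)^3=0$. In the Weil representation $y$ has order at most $2$. So every triple commutator of $y$ with polynomials in the real coordinates of $\sA$ vanishes.

Let $x\in\sA^\reg$. It follows that the functional $\phi\mapsto(y\phi)(x)$ vanishes on $\|\cdot-x\|^4I^l_m$. Take $\chi\in C_c^\infty(\sA^\reg)$ equal to $1$ near $x$. By Proposition \ref{Reg}(1), this subspace contains $(1-\chi)\phi$. Hence $(y\phi)(x)=(y(\chi\phi))(x)$. Since $\chi\phi\in I_\cap$, the claim follows.

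By the first part of the Key Lemma, $\fA$ now acts continuously on $I^l_m$ too. Differentiating along one-parameter subgroups gives $gbg^{-1}=\Ad(g)b$ on both spaces, for $g\in\sG^2$ and $b\in\fA$. Put
$$U(t):=\big(g_1\psi(t_1P_1)g_1^{-1}\big)\cdots\big(g_L\psi(t_LP_L)g_L^{-1}\big),\qquad t\in[0,1]^L.$$
On each of the two spaces this is an equicontinuous family of automorphisms, and $U(t)bU(t)^{-1}=\alpha_t(b)$. The operators $U(t)^{\pm1}$ and $b$ preserve $I_\cap$, and their two actions agree there.

\emph{Step 2. Comparison of seminorms.}
Let $I,I'$ be the two spaces, in either order, and let $\gN$ be a continuous seminorm on $I$. Then $\gN_1:=\sup_t\gN\circ U(t)$ is also a continuous seminorm. By Proposition \ref{Reg} there are $d\geq 0$ and continuous seminorms $\gN_2$ on $I$ and $\gN'$ on $I'$ such that
\begin{align}
\gN_1(u(\Delta)\phi)&\le\|u\|_d\,\gN_2(\phi)&&(u\in\cT,\ \phi\in I),\label{Est1}\\
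\gN_1(u(\Delta)\phi)&\le\|u\|_d\,\gN'(\phi)&&(u\in\cT_0,\ \phi\in I').\label{Est2}
\end{align}
Apply the Key Lemma with $k:=d+1$, and put $u(x):=x^k(1+x\bar x)^{-k}$. Every $\phi\in I$ can be written as
$$\phi=\sum_jU(t^j)\,u(\Delta)\phi_j,\qquad\text{where}\quad\phi_j:=(1+\Delta\bar\Delta)^kU(t^j)^{-1}b_j\phi.$$
Since $u$ vanishes at $0$ to order greater than $d$, cutting it off near $0$ gives $u_\eps\in\cT_0$ with $\|u-u_\eps\|_d\to0$. Put
$$\phi^\eps:=\sum_jU(t^j)\,u_\eps(\Delta)\phi_j\in I_\cap.$$
By (\ref{Est1}), $\gN(\phi-\phi^\eps)\to0$. As $\gN$ is arbitrary, $I_\cap$ is dense in $I$.

If $\phi\in I_\cap$ then $\phi_j\in I_\cap$, and (\ref{Est2}) gives
$$\gN(\phi)=\lim_{\eps\to0}\gN(\phi^\eps)\le\|u\|_d\sum_j\gN'(\phi_j).$$
The right hand side is a continuous seminorm of $\phi\in I'$.

By symmetry, $I$ and $I'$ induce the same topology on their common dense subspace $I_\cap$. Both are complete, and convergence in either of them implies pointwise convergence. Hence $I=I'$.
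\end{proof}

From now on we write $I_m$ for this space.

\begin{proof}[Proof of Theorem \ref{Main}]
It suffices to show that the two images of $\Omega$ are equal as sets. By Lemma \ref{Moves}(3) and Property \ref{Sch}(2), the test vectors on the linear side define exactly the functions in $\cK(Z;A,B)$.

\emph{Step 1. A cover of the base.}
Fix $n+1$ distinct radii in $(0,1)$. Let $\varrho$ be one of them and let $k+l=n$. Let $\cU=\cU_0\times\cU_1$ be the open set of monic polynomials $p=p_0p_1$, where $p_0$ has $k$ roots, all inside the circle of radius $\varrho$, and $p_1$ has $l$ roots, all outside it. These finitely many sets cover the space of all $p$. By Property \ref{Sch}(1), it is enough to compare test functions on the preimages of one such $\cU$.

For $\varphi$ holomorphic near $1$ and near the roots of $p$, let $\Lambda(\varphi)$ be the sum of the residues of $\varphi\,p^*/((T-1)p)$ at these points. On the linear side $p^*/p=1-r(T-A)^{-1}v$. So on the two sides we have
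\begin{equation}\label{Lam}
\Lambda(\varphi)=\langle e,\varphi(a)e\rangle\qquad\text{and}\qquad\Lambda(\varphi)=\varphi(1)-r\,\frac{\varphi(A)-\varphi(1)}{A-1}\,v.
\end{equation}
Put $\kappa_0(T):=T/(T-1)$ and $\kappa_1(T):=(T-1)/T$. Let $\mathbf 1_0$ and $\mathbf 1_1$ be the indicator functions of the inside and the outside of the circle. For $p\in\cU$ define $\iota(p,p^*)\in\sA_{2k}\times\sA_{2l+1}$ as follows. For $s=0,1$, the polynomial of the $s$-th component has as roots the images under $\kappa_s$ of the roots of $p_s$, and its moments are $q_i=\Lambda(\mathbf 1_s\kappa_s^i)$.

We will show that on both sides the orbital integrals form the image $\mathcal J$ of the map
$$\Sc(\cU)\ctp I_{2k}\ctp I_{2l+1}\to C^\infty(\sQ^\reg),\qquad f\otimes\phi_0\otimes\phi_1\mapsto f(p)\cdot\iota^*(\phi_0\otimes\phi_1).$$

\emph{Step 2. The orthogonal side.}
By Witt's theorem and induction of orbital integrals, we may replace the $\Or(W)$-space $\SO(V)$ by the $\Or(V)$-space of pairs $(g,e)$ with $\langle e,e\rangle=1$. Over $\cU$, the spectrum of $a$ gives an orthogonal decomposition $V=V_0\oplus V_1$ with $\dim V_0=2k$ and $\dim V_1=2l+1$. Write $e=w_0+w_1$ and put
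$$X_0:=(1+g)(1-g)^{-1}\in\so(V_0),\qquad X_1:=(1-g)(1+g)^{-1}\in\so(V_1).$$
Then $X_s^2=\kappa_s(a)$ on $V_s$. By (\ref{Lam}), the invariants of $(X_0,w_0)$ and $(X_1,w_1)$ are $\iota(p,p^*)$.

Use induction of orbital integrals again. We get the $\Or(V_0)\times\Or(V_1)$-orbital integrals on the manifolds of such tuples $(X_0,w_0,X_1,w_1)$, where $V_0$ and $V_1$ run over all quadratic spaces of the given dimensions. Each of these manifolds is closed in $\cU\times\prod_s(\so(V_s)\times V_s)$. It is the graph of $p$, intersected with the smooth quadric $\langle w_0,w_0\rangle+\langle w_1,w_1\rangle=1$. By Property \ref{Sch}(2) and (3), the orbital integrals form $\mathcal J$.

\emph{Step 3. The linear side.}
Over $\cU$, the space $Z$ is induced from the $G_l\times G_k$-space $Z'$ on which $A=A_1\oplus A_0$, where $A_s$ has characteristic polynomial $p_s$. By Lemma \ref{Moves}(1), induction of orbital integrals applies. So we may work with $\cK(Z';A,B)$.

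Let $v_s$ and $r_s$ be the components of $v$ and $r$. Put
$$D:=A_0-1,\qquad d:=1+r_0D^{-1}v_0,\qquad C_0:=A_0D^{-1},\qquad \mathbf C_1:=\mat d{-r_1A_1^{-1}}{v_1}{1-A_1^{-1}}.$$
The map $Z'\to\cU\times Y_{2k}\times Y_{2l+1}$ given by $p$, $(C_0,v_0,-r_0D^{-1})$ and $\mathbf C_1$ is a closed embedding. By (\ref{Lam}), the invariants of its last two components are $\iota(p,p^*)$. The polynomials $p,p^*$ are coprime exactly when $v$ and $r$ are both cyclic, and this can be checked block by block. Together with the chains below, this shows that $(p,p^*)$ is regular if and only if $\iota(p,p^*)$ is.

Consider the two chains
\begin{gather*}
A=A_1\oplus A_0\ \sim\ A_0\ \sim\ C_0,\\
B\ \sim\ 1\oplus B\ \sim\ \mat1{-r}v{A-1}\ \sim\ \mat d{-r_1}{v_1}{A_1-1}\oplus D\ \sim\ \mat d{-r_1}{v_1}{A_1-1}\ \sim\ \mathbf C_1.
\end{gather*}
Every step consists of adding or removing an identity block, multiplying by block unipotent matrices, or multiplying by a block copy of $A_1^{-1}$ or $D^{-1}$. On the members of a finite open Nash cover of $Z'$ we can lift $A_1$ and $D$ continuously, and there Lemma \ref{Moves}(1) applies to every step.

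Each of $A_1$ and $D$ is used exactly once in each chain. Changing its lift therefore changes both $\wt C_0$ and $\wt{\mathbf C}_1$. This has no effect on functions that are genuine in both variables. So the local identifications glue to an equality
$$\cK(Z';A,B)=\cK(Z';C_0,\mathbf C_1).$$
It is $G_l\times G_k$-equivariant, because $\T$ respects products, block embeddings and canonical lifts. By Property \ref{Sch} and Theorem \ref{LieMain}, the orbital integrals form $\gamma\mathcal J$, where $\gamma$ is the sign that compares our choices of lifts.

If $F=\C$ then $\gamma$ is constant. Let $F=\R$. Both choices of lifts are continuous on the whole set $\{p\in\cU,\ p(0)p^*(1)\ne0\}$, so $\gamma$ is locally constant on it. The sets $\{p_0\in\cU_0\mid\pm p_0(0)>0\}$ are connected, since any path in the half-space $\pm p_0(0)>0$ can be moved into $\cU_0$ by scaling the roots. Hence $\gamma$ depends only on the component of $\cU$ and on the signs of $\det C_0$ and $\det\mathbf C_1$. By (\ref{SignW}), multiplication by these signs preserves $I_{2k}$ and $I_{2l+1}$. Thus $\gamma\mathcal J=\mathcal J$.
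\end{proof}

\section{Proof of the compatibility with the Weil representations}\label{SecWeil}

In this section we prove Theorem \ref{Compat}. In \S\ref{SubSecond} we treat the second factor of $\sG^2$ by fixing $p$. In \S\ref{SubFirst} we treat the first factor by fixing $q_0$ and using induction on $m$.

\subsection{The second factor}\label{SubSecond}
By continuity, it is enough to consider points where $p$ is separable and $p(0)\neq0$. Fix such a $p$ and a matrix $A$ with characteristic polynomial $p$. Put $K:=F[A]=\prod K_i$ and $L:=K[t]/(t^2-A)$, and let $\eta$ be the character of $K^\times$ attached to $L$.

For even $m$, parametrize the fiber of $\sA$ over $p$ by $\nu\in K$, where $q_i=\tr_{K/F}(\nu A^i)$. For odd $m$, use $(\nu,\tau)\in K\times F$, with the same formula for $i\geq1$ and with $q_0=\tr_{K/F}\nu+\tau$. The regular points are those where $\nu$ and $\tau$ are invertible.

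Fix a coset $\delta N(L^\times)$ for $\nu$ and, if $m$ is odd, a coset $\epsilon F^{\times2}$ for $\tau$. Let $\Pi$ be the completed tensor product of the representations of Proposition \ref{RankOne} for the fields $K_i$, taken with the characters $\psi\circ\tr_{K_i/F}$. If $m$ is odd, include also the even part of $\omega_{\epsilon x^2}$, viewed as a space of functions of $\tau=\epsilon x^2$. By Property \ref{Sch}(3), $\Pi$ is a representation of $\sG$ on a space of functions on the chosen cosets. It suffices to show that on both sides the restriction of $\Omega$ to these cosets is a $\sG$-map into $\Pi$.

\emph{The orthogonal side.} The points in question come from $W=L$ with the form $\tr_{K/F}(\delta w\bar w)$ and with $X=t$. For odd $m$ we add a line with the form $\epsilon x^2$, on which $X=0$. The coordinates are $\nu=\delta w\bar w$ and $\tau=\epsilon x^2$. The centralizer of $X$ is $\{u\bar u=1\}$, times $\{\pm1\}$ if $m$ is odd. Lemma \ref{Aver} gives a $\sG$-map $\Psi\mapsto\Psi^X\in\Sc(W)$. Now apply $J'$ in each factor, and average over $\pm1$ on the additional line.

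\emph{The linear side for even $m$.} Fix a lift $\wt A$. We have $\T_t\wt A=\eta(t)\wt A$ for $t\in K^\times$. Indeed, after conjugation this can be checked block by block, using \S\ref{SubGen}. For a block with $K_i=\R$ the sign is the Hilbert symbol $(A_i,t_i)$. For $K_i=\C$ it is trivial by connectedness.

Identify $F^n$ with $K$, and $F_n$ with $K$ through the trace form. Then $\nu=rv$. Lemma \ref{Aver} gives a $\sG$-map $\Phi\mapsto\Phi^A\in\Sc(K\times K)$, and
$$\Omega(\Phi)(\nu)=\pm\int_{K^\times}\eta(t)\,\Phi^A(t^{-1},\nu t)\,d^\times t.$$
The sign does not depend on $\nu$, because $\nu\mapsto(\wt A,1,\nu)$ is a continuous family in the cyclic locus, parametrized by the connected set $K$. So this map is the product of the maps $J$.

\emph{The linear side for odd $m$.} Restrict $\Phi$ to the matrices $\bA$ with the given block $A$, and use on them the coordinates $v$, $rA^{-1}$ and $\tau=d-rA^{-1}v$. We claim that this restriction is a continuous $\sG$-map to $\omega_{rA^{-1}v}\ctp\theta_2$.

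Right translation by $1\oplus A^{-1}$ commutes with $\sG^{(0)}$ and reduces the claim to $A=1$. Conjugate by a permutation matrix that moves the index $0$ to the last place. Now apply Proposition \ref{Theta}(3) $n$ times, and set the off-diagonal entries of the $n\times n$ block equal to zero. This proves the claim.

The lifts of $\bA$ are products of canonical lifts, of $\wt\tau\oplus1$ and of $1\oplus\wt A$. So $K^\times$ acts on them through $\eta$, as before, and we conclude as in the even case. The undetermined signs may now depend on the sign of $\tau$, but that is fixed on our coset. The last factor of $\Pi$ is supplied by Proposition \ref{Theta}(2).

\subsection{The first factor}\label{SubFirst}
For $m\le1$ the first factor acts trivially. Assume that Theorem \ref{Compat} holds for $m-1$. Fix $c\in F^\times$. By continuity, it is enough to prove the required identity on $\{q_0=c\}$.

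Put $R(T):=\sum q_iT^{-i-1}$, and use primes for the same objects on $\sA_{m-1}$. We identify $\{q_0=c\}\subset\sA_m$ with $\sA_{m-1}$ by
\begin{equation}\label{Desc}
TR=\frac c{1-R'},\qquad p=\begin{cases}Tp'(1-R')&\text{if $m$ is even,}\\p'(1-R')&\text{if $m$ is odd.}\end{cases}
\end{equation}
In each of the three descents below, (\ref{Desc}) follows from the Schur complement formula.

\emph{The orthogonal side.} Fix $w$ with $\langle w,w\rangle=c$. Let $W':=w^\perp$, with the form $\langle\cdot,\cdot\rangle':=-c^{-1}\langle\cdot,\cdot\rangle$. Let $X'$ be the compression of $X$ to $W'$, and let $w':=Xw$. Then $X\mapsto(X',w')$ identifies $\so(W)$ with $\so(W')\times W'$, and
$$\tfrac12\tr X^2=\tfrac12\tr X'^2+\langle w',w'\rangle'.$$
The Schur complement of $t-X'$ in $t-X$ is $t(1-R'(t^2))$, which gives (\ref{Desc}). Comparing Gram determinants gives
\begin{equation}\label{DescDelta}
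\Delta_m=\pm c^m\Delta_{m-1}.
\end{equation}
By Witt's theorem, the spaces $W$ that represent $c$ correspond bijectively to the spaces $W'$. Lemma \ref{Aver}, applied to the orbit of $w$, gives a test function $\Psi'$ for $m-1$ with $\Omega(\Psi')=\Omega(\Psi)|_{q_0=c}$.

\emph{The linear side for even $m$.} Apply Lemma \ref{Aver} to the orbit of $(v,r)=(e_1,ce_1^t)$, whose stabilizer is $1\oplus G_{n-1}$. We get $\Phi'\in\theta_{2n}=\cE_{m-1}$, and $A$ becomes the matrix $\bA'$ of the odd model. The Schur complement of $T-A'$ in $T-A$ is $T(1-R')$, which gives (\ref{Desc}).

\emph{The linear side for odd $m$.} Put $(A',v',r'):=(A-vr/c,\,v/c,\,r)$. Then
$$\mat crvA=\mat10{v'}1(1\oplus A')\mat1{r'}01(c\oplus1).$$
We have $1+r(T-A)^{-1}v/c=(1-R')^{-1}=p'/p$, which gives (\ref{Desc}). By Proposition \ref{Theta}(3), the restriction of $\Phi$ to $\{d=c\}$ is given by a constant multiple $\Phi'\in\cE_{m-1}$ of $((\wt c\oplus1)\Phi)^\flat$.

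In both linear cases, $v$ is cyclic if and only if $v'$ is. So the lifted sections for $m$ and for $m-1$ differ by a sign that is continuous on $\{\det\bA'\neq0\}$. By (\ref{SignW}) this sign depends only on $W'$, and we absorb it into the map $\Psi\mapsto\Psi'$. After that, $\Omega(\Phi)=\Omega(\Psi)$ holds on $\{q_0=c\}$ if and only if $\Omega(\Phi')=\Omega(\Psi')$.

Finally, the maps $\Psi\mapsto\Psi'$ and $\Phi\mapsto\Phi'$ intertwine the action of $(g,1)\in\sG^2$ with the action of $(g,g)$. On the orthogonal side this follows from the formula for $\frac12\tr X^2$. On the linear side it follows from the definitions if $m$ is even, and from Proposition \ref{Theta}(3) if $m$ is odd. The induction hypothesis completes the proof of Theorem \ref{Compat}.\qed

\section{Proof of the Key Lemma}\label{SecKey}

In this section $W=\C^m$, $G=\Or(W)$ and $\g=\so(W)$. The action of $\g$ by vector fields gives a map $\g\to\cD$. The ideal $(\cD\g)^G$ of $\cD^G$ maps to zero in $\fA$.

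\subsection{Generators}

\begin{prop}\label{PBW}
There are elements $a_i=\Ad(g_i)P_i$, $1\le i\le L$, where $g_i\in\sG^2$ and the $P_i$ are polynomials with real coefficients, such that the ordered monomials $a_1^{n_1}\cdots a_L^{n_L}$ span $\fA$.
\end{prop}
\begin{proof}
Use the Bernstein filtration. Then $\gr\cD$ is the algebra of polynomials in $(X,Y,w_1,w_2)\in\g^2\times W^2$. The two factors of $\sG^2$ act in the standard way on the pairs $(X,Y)$ and $(w_1,w_2)$. The algebra $\gr\fA$ is a quotient of the algebra of invariants, and in it the moment map equation holds:
$$[X,Y]=\kappa\big(\langle w_2,\cdot\rangle w_1-\langle w_1,\cdot\rangle w_2\big),\qquad\text{for a constant }\kappa\ne0.$$
By the first fundamental theorem for $\Or(W)$, the invariants are generated by the functions $\tr u$ and $\langle w_i,uw_j\rangle$, where $u$ is a word in $X,Y$. By the moment map equation, interchanging two adjacent letters of $u$ changes such a function by a polynomial in the functions attached to shorter words. So symmetrized words suffice. They are linear combinations of the powers $S^s$, where $S=xX+yY$.

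If $s$ is odd, then $\langle w_i,S^sw_i\rangle=0$, and $\langle w_1,S^sw_2\rangle$ is a multiple of $\tr([X,Y]S^s)=0$. If $s$ is even, then $\langle w_i,S^sw_j\rangle$ is obtained by polarization from $\langle w,S^sw\rangle$, where $w=x'w_1+y'w_2$.

Since $\SL_2(\R)$ is Zariski dense in $\SL_2(\C)$, it follows that $\gr\fA$ is generated by the symbols of the $\sG^2$-conjugates of the polynomials $\tr X^{2s}$ and $q_s$. This algebra is commutative and finitely generated. So finitely many of the conjugates suffice, and their ordered monomials span $\fA$.
\end{proof}

\subsection{An estimate for weights}
Let $m\geq1$, and let $\sh\in\cD^G$ be the Euler operator of $W$, shifted by $m/2$. Let $\cD^G_j$ be the $j$-eigenspace of $\ad\sh$ on $\cD^G$.

\begin{prop}\label{Weight}
Let $x\neq0$ be a vector in a $\cD^G$-module that is killed by $(\cD\g)^G$. Suppose that $\sh x=cx$ with $c\in\R$, and that $\cD^G_jx=0$ for all $j>0$. Then $c<0$.
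\end{prop}

Assume, to the contrary, that $c\geq0$. Put
$$M:=\cD\Big/\Big(\cD\g+\cD(\sh-c)+\sum_{j>0}\cD\,\cD^G_j\Big).$$
Since $G$ is reductive, the $G$-invariant elements of this left ideal kill $x$. Hence $M\ne0$. The group $G\times\C^\times$ acts algebraically on $M$, and its Lie algebra acts by left multiplication by $\g$ and by $\sh-c$. By construction, $M^G$ has no vectors of positive $\C^\times$-weight.

Let $H:=\SO(W)\times\C^\times$, and let $\chi$ be the character of $H$ given by the second factor. Fix a maximal torus and a Borel subgroup of $H$. Let $\n$ be the nilradical and let $\rho$ be the half-sum of the positive roots. Fix a rational inner product on the weights that is invariant under the Weyl group, and for which $\chi$ is a unit vector orthogonal to the weights of $\SO(W)$. Let $\Sigma$ be the set of \emph{lowest} weights of the irreducible $H$-submodules of $M$.

\begin{lemma}\label{Cone}
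There is a non-empty finite union $\mathcal C$ of rational polyhedral cones in the antidominant chamber such that:
\begin{enumerate}
\item $\Sigma$ lies within bounded distance of $\mathcal C$;
\item if $\nu\in\mathcal C$ is rational, then $N\nu\in\Sigma$ for all sufficiently divisible $N>0$;
\item $\chi\notin\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
As a $G\times\C^\times$-module, $M$ is isomorphic to $\gr M$, which is a non-zero quotient \emph{algebra} of $\gr\cD$. The lowest weight vectors span a finitely generated subalgebra $B\subset\gr M$ \cite[Theorem 9.4]{Gro}. Let $\mathcal C$ be the union of the cones spanned by the weights of $B/\mathfrak p$, where $\mathfrak p$ runs over the minimal primes.

The module $B$ has a finite filtration whose quotients are finitely generated graded modules over the rings $B/\mathfrak p$. This gives (1). A rational point of $\mathcal C$ has a positive multiple that is the weight of a non-nilpotent element of $B$. This gives (2).

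An element of $B$ of weight $j\chi$, $j>0$, is $\SO(W)$-invariant. Its $G$-invariant component is zero, so it transforms under $G$ by $\det$. Its square is then $G$-invariant of positive weight, and hence zero. This gives (3).
\end{proof}

Let $\nu_0\in\mathcal C$ be a point closest to $\chi$, and put $\lambda:=\chi-\nu_0\neq0$. The point $\nu_0$ is rational, since it is the projection of $\chi$ to the span of a face. Since $\mathcal C$ is a cone,
$$\langle\lambda,\nu_0\rangle=0\qquad\text{and}\qquad k:=\langle\lambda,\chi\rangle=|\lambda|^2>0.$$
Since $\chi$ is central, $\lambda$ is dominant, and it has the same stabilizer in the Weyl group as $\nu_0$.

Let $E\subset\cD$ be the span of those coordinates and first order partial derivatives whose weights $\alpha$ satisfy $\langle\lambda,\alpha\rangle>0$. The elements of $E$ commute with each other, and $[\n,E]\subset E$. Let $x_i$ be a basis of weight vectors of $E$, with weights $\alpha_i$, and put $\lambda_i:=\langle\lambda,\alpha_i\rangle$. The coordinates on $\g$ have as weights the roots and $0$. The coordinates on $W$ have weights $\chi+\mu$, where $\mu$ runs over the weights of $W$, whose sum is zero. Therefore
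\begin{equation}\label{Energy}
d:=\frac12\sum_i\lambda_i=2\langle\lambda,\rho\rangle+\frac12\sum_\mu|k+\langle\lambda,\mu\rangle|\ \geq\ 2\langle\lambda,\rho\rangle+\frac{mk}2.
\end{equation}

\begin{lemma}\label{Step}
Let $\nu\in\Sigma$ and suppose that $\langle\lambda,\nu\rangle\geq0$. Then there are $\nu'\in\Sigma$, an element $\mathsf w$ of the Weyl group, and a sum $\sigma$ of the $\alpha_i$ over a non-empty set of indices, such that $\mathsf w(\nu'-\rho)=\nu+\sigma-\rho$.
\end{lemma}
\begin{proof}
We compute the component of weight $\nu-2\rho$ of $H^\bullet(\n\ltimes E,M)$ in two ways.

Let $y_i\in\cD$ be the linear elements of weight $-\alpha_i$ with $[x_i,y_j]=\delta_{ij}$. View $\lambda$ as an element of the Lie algebra of the torus. The operator $\sh$ and the vector fields from $\g$ are symmetrically ordered. So $\lambda$ acts on $M$ as $-\sum\lambda_i(y_ix_i+\frac12)-kc$.

On the complex $\wedge^\bullet E^*\otimes M$, let $\epsilon_i$ and $\iota_i$ be the operators of exterior and interior multiplication. The differential is $\partial=\sum\epsilon_ix_i$. For $s:=\sum\lambda_i\iota_iy_i$ we have
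$$\partial s+s\partial=\sum_i\lambda_i(\epsilon_i\iota_i+y_ix_i).$$
Thus $\lambda$ acts on this complex as $-(\partial s+s\partial)-d-kc$, and on $H^\bullet(E,M)$ by the scalar $-d-kc$. By the Hochschild--Serre spectral sequence, its eigenvalues on $H^\bullet(\n\ltimes E,M)$ are at most $-d-kc\le-d$. By (\ref{Energy}), $\langle\lambda,\nu-2\rho\rangle>-d$. So the component of weight $\nu-2\rho$ vanishes.

On the other hand, filter $\wedge^\bullet E^*$ by a flag that is stable under the Borel subgroup and refines the filtration by degree. This filters the complex $\wedge^\bullet\n^*\otimes\wedge^\bullet E^*\otimes M$. In our weight, the cohomologies of the graded pieces are the spaces $H^\bullet(\n,M)_{\nu+\sigma-2\rho}$, one for each set of indices. For the empty set this space is non-zero, since its top degree is $(M/\n M)_\nu$. The total cohomology vanishes, so the space must also be non-zero for some non-empty set.

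By Kostant's theorem \cite{Kos}, the weights of $H^\bullet(\n,M)$ have the form $\mathsf w(\nu'-\rho)-\rho$ with $\nu'\in\Sigma$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Weight}]
Put $\gamma:=\min\lambda_i>0$ and $C:=\sum|\alpha_i|$. Fix $0<\eps<\gamma/C^2$ so small that every closed Weyl chamber that meets the ball of radius $2C\eps$ around $\nu_0$ contains $\nu_0$. Let $N$ be large and sufficiently divisible. We construct $\nu^{(j)}\in\Sigma$, for $0\le j\le\eps N$, such that
$$\langle\lambda,\nu^{(j)}\rangle\geq j\gamma,\qquad|\nu^{(j)}-\rho-N\nu_0|\le jC+|\rho|.$$

Take $\nu^{(0)}:=N\nu_0$. Given $\nu=\nu^{(j)}$, let $\nu^{(j+1)}:=\nu'$ be given by Lemma \ref{Step}. The point $(\nu+\sigma-\rho)/N$ lies in the ball above and in the $\mathsf w$-translate of the antidominant chamber. So this translate contains $\nu_0$. Hence $\mathsf w$ fixes $\nu_0$, and therefore also $\lambda$. Both inequalities for $j+1$ follow.

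Let $\nu_1$ be a limit point of $\nu^{(\lfloor\eps N\rfloor)}/N$ as $N\to\infty$. By Lemma \ref{Cone}(1), $\nu_1\in\mathcal C$. We have $\langle\lambda,\nu_1-\nu_0\rangle\geq\gamma\eps$ and $|\nu_1-\nu_0|\le C\eps$. Hence
$$|\chi-\nu_1|^2\le|\lambda|^2-2\gamma\eps+C^2\eps^2<|\lambda|^2.$$
This contradicts the choice of $\nu_0$.
\end{proof}

\subsection{The ideal generated by a power of $\Delta$}

\begin{prop}\label{Ideal}
$\fA_m\Delta_m^k\fA_m=\fA_m$ for all $m$ and $k$.
\end{prop}
\begin{proof}
We use induction on $m$. The case $m=0$ is trivial. Put $J:=\fA_m\Delta_m^k\fA_m$.

\emph{Step 1. The ideal $J$ contains a power of $q_0$.}
For $w$ with $q_0=\langle w,w\rangle\neq0$, we identified $\so(W)$ with $\so(W')\times W'$ in \S\ref{SubFirst}. The space $W'$ is isometric to $\C^{m-1}$, uniquely up to $\Or_{m-1}(\C)$. So an invariant differential operator for $m-1$ defines a differential operator in the variable $X$. It depends regularly on $w$ and is $G$-invariant. This gives a homomorphism into $\cD^G[q_0^{-1}]$ whose image commutes with $q_0$.

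By (\ref{Desc}), the set $\{q_0\neq0\}\subset\sA_m$ is $\C^\times\times\sA_{m-1}$. On invariant functions, our operators act as the original ones on the second factor. So every element of $\fA_{m-1}$ lies in $\fA_m$ after multiplication by a power of $q_0$, with which it commutes. By induction, $1=\sum b_i\Delta_{m-1}^kb_i'$ in $\fA_{m-1}$. Multiplying by a high power of $q_0$ and using (\ref{DescDelta}), we get $q_0^N\in J$.

\emph{Step 2. The ideal $J$ is everything.}
Suppose that $\fA_m/J\ne0$. The second copy of $\mathfrak{sl}_2$ acts on it by left multiplication. This copy is spanned by $q_0$, $\sh$ and the Laplacian of $W$. By Step 1, its annihilator in $U(\mathfrak{sl}_2)$ contains $q_0^N$. The associated variety of the annihilator is then a conjugation invariant subset of a hyperplane, and so it is $\{0\}$. Thus the annihilator has finite codimension.

Hence $\sh$ acts on $\fA_m/J$ semisimply, with finitely many eigenvalues, which are integers and symmetric about $0$. Let $x$ be an eigenvector with the largest eigenvalue $c$. Then $c\geq0$, and $\cD^G_jx=0$ for $j>0$. This contradicts Proposition \ref{Weight}.
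\end{proof}

\begin{proof}[Proof of the Key Lemma (Lemma \ref{Key})]
Take the $a_i$ from Proposition \ref{PBW}. Each of them is a linear combination of iterated commutators of $\mathfrak s$ with $P_i$. This proves the first assertion.

Let $\mathfrak R$ be the right ideal generated by the elements $\alpha_t(\Delta^k)$, $t\in[0,1]^L$. The function $t\mapsto\alpha_t(\Delta^k)$ is a polynomial, so $\mathfrak R$ contains its coefficients. Hence it contains all the elements
$$(\ad a_1)^{n_1}\cdots(\ad a_L)^{n_L}(\Delta^k).$$
Apply the identity $a^nb=\sum_j\binom nj(\ad a)^j(b)\,a^{n-j}$ successively to $a_L,\dots,a_1$. It shows that $\mathfrak R$ contains all the elements $a_1^{n_1}\cdots a_L^{n_L}\Delta^k$. By Proposition \ref{PBW}, $\mathfrak R\supset\fA\Delta^k\fA$. By Proposition \ref{Ideal}, $1\in\mathfrak R$.
\end{proof}

\appendix
\section{The exceptional representation}\label{App}

In this appendix we prove Proposition \ref{Theta}. We use three known facts.
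\begin{itemize}
\item[(E1)] The restriction of $\theta_2$ to $\sG$ is the sum of the even parts of the $\omega_{\epsilon x^2}$. This is the classical realization of the even Weil representation as a Langlands quotient.
\item[(E2)] A non-zero continuous equivariant map from a smooth Fr\'echet representation of moderate growth to $\theta_N$ is onto. This follows from the Casselman--Wallach theorem \cite[Chapter 11]{Wal}.
\item[(E3)] There is a constant $\alpha$ such that the standard generators of $\gl_{2n}$ satisfy $\sum_cE_{ac}E_{cb}=\alpha E_{ab}$ on $\theta_{2n}$ for all $a\neq b$.
\end{itemize}

Let us explain (E3). Such a relation holds in every module induced from a character of the parabolic subalgebra of type $(n,n)$ \cite{Osh}. One of these modules has infinitesimal character $\rho/2$, which is that of $\theta_{2n}$. For $F=\R$, the annihilator of $\theta_{2n}$ is the unique maximal ideal with this infinitesimal character \cite{Hua,Luc}, so it contains the relation. For $F=\C$, the representation $\theta_{2n}$ is the spherical constituent of the representation induced from $|\det|^{1/4}\otimes|\det|^{-1/4}$. So the relation holds for both the holomorphic and the antiholomorphic generators.

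Let $\ell_1$ be evaluation at $x=1$ on the summand $\epsilon=1$ in (E1). The element $\operatorname{diag}(x,x^{-1})$ acts by dilation times $|x|^{1/2}$, and the connected center acts trivially. For $F=\R$, the element $\operatorname{diag}(-1,1)$ interchanges the two summands and their Whittaker functionals. This gives part (2), and part (1) for $n=1$. Part (3) is trivial for $n=0$. We now pass from $\ell_n$ to $\ell_{n+1}$.

\subsection{The Fourier--Jacobi map}
Embed $\wt G_{2n}$ in $\wt G_{2n+2}$ by letting it act on the span of the $e_i,f_i$ with $i\geq1$. We choose the lift that takes $\wt C\oplus1$ to $1\oplus\wt C\oplus1$. For a vector $z$ in this span and a functional $z^*$ on it, put
$$\mathsf x(z):=1+z\otimes f_0^*,\qquad\mathsf y(z^*):=1+e_0\otimes z^*,\qquad u_0(t):=1+t\,e_0\otimes f_0^*.$$
These elements generate a Heisenberg group, and $\mathsf x(z)\mathsf y(z^*)=u_0(-z^*(z))\,\mathsf y(z^*)\mathsf x(z)$.

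\begin{lemma}
There is a continuous surjection $j:\theta_{2n+2}\to\theta_{2n}$ such that
$$j\circ\mathsf y(z^*)=j,\qquad j\circ u_0(t)=\psi(t)j,\qquad j\circ g=|\det g|^{-1/2}\,g\circ j\quad(g\in\wt G_{2n}).$$
\end{lemma}
\begin{proof}
Use a Borel subgroup for which $e_0,f_0$ are the first two basis vectors. Restrict the functions in $\theta_{2n+2}\subset\operatorname{Ind}(\tau_{2n+2}\delta_B^{-1/4})$ to $\sG^{(0)}\times\wt G_{2n}$. This map is non-zero, equivariant, and invariant under the $\mathsf y(z^*)$.

The intertwining operator that defines $\theta_{2n+2}$ is a product whose last factor is the long intertwining operator of the Levi subgroup $G_2\times G_{2n}$. So the restrictions lie in a finite direct sum of representations of the form
$$\omega_{\epsilon x^2}^{\mathrm{even}}\ctp\big(\theta_{2n}\otimes|\det|^{-1/2}\big).$$
Here $|\det|^{-1/2}$ is the fourth root of the modulus character of the parabolic subgroup. Choose a summand to which the projection is non-zero. The projection has dense image. After translating by the element that changes the sign of $e_0$, if necessary, we may assume that $\epsilon=1$. Here we use that $\theta_{2n}$ is isomorphic to its twist by $(\det,-1)$, by the uniqueness of $\tau_{2n}$. Now compose with evaluation at $x=1$. The resulting map is non-zero, so it is onto by (E2).
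\end{proof}

For $\xi\in\theta_{2n+2}$ put $\cR\xi(z):=j(\mathsf x(z)\xi)$. Then
\begin{equation}\label{Heis}
\begin{gathered}
\cR(\mathsf x(z')\xi)(z)=\cR\xi(z+z'),\qquad\cR(\mathsf y(z^*)\xi)(z)=\psi(-z^*(z))\,\cR\xi(z),\\
\cR(g\xi)(z)=|\det g|^{-1/2}\,g\,\cR\xi(g^{-1}z).
\end{gathered}
\end{equation}

\begin{lemma}\label{Onto}
The map $\cR$ is a continuous surjection from $\theta_{2n+2}$ to $\Sc(F^{2n})\ctp\theta_{2n}$.
\end{lemma}
\begin{proof}
In each seminorm of $\theta_{2n}$, the functions $\cR\xi$ have polynomial growth of a degree that does not depend on $\xi$. By (\ref{Heis}), differentiation and multiplication by polynomials are realized by continuous operators on $\theta_{2n+2}$. So $\cR\xi$ is a Schwartz function and $\cR$ is continuous.

By (\ref{Heis}) and a partial Fourier transform, Schwartz functions on the Heisenberg group act on $\cR\xi$ by integral operators with Schwartz kernels. Every Schwartz kernel arises in this way, from a function that depends on it continuously and linearly. Define
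$$\mathcal P:\Sc(F^{2n})\ctp\theta_{2n+2}\to\theta_{2n},\qquad\mathcal P(\phi\otimes\xi):=\int\phi(z)\,\cR\xi(z)\,dz.$$
By \cite{DM}, applied to the Heisenberg group, each $j(\xi)=\cR\xi(0)$ lies in the image of $\mathcal P$. So $\mathcal P$ is onto. Hence
$$1\ctp\mathcal P:\Sc(F^{2n}\times F^{2n})\ctp\theta_{2n+2}\to\Sc(F^{2n})\ctp\theta_{2n}$$
is onto as well. This map applies a Schwartz kernel to $\cR\xi$, so it factors through $\cR$.
\end{proof}

\subsection{Proof of Proposition \ref{Theta}}
Write $z=(\zeta,x)$, according to the $e_i$ and the $f_i$. Define
$$\xi^\flat(x,y):=\int_{F^n}\psi(-y\zeta)\,\cR\xi(\zeta,-x)\,d\zeta,\qquad\ell_{n+1}(\xi):=\ell_n(\xi^\flat(0,0)).$$
By Lemma \ref{Onto}, the map $\xi\mapsto\xi^\flat$ is continuous and onto, and $\ell_{n+1}\neq0$. The partial Fourier transform turns the linear action in (\ref{Heis}) into the Weil representation. This gives the equivariance in part (3).

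\emph{Part (1).} The group $\{u(X)\}$ is generated by the elements $u_0(t)$, $\mathsf x(\zeta,0)$ and $\mathsf y(0,y)$, together with the corresponding subgroup of $G_{2n}$. So $\ell_{n+1}\circ u(X)=\psi(\tr X)\ell_{n+1}$, by (\ref{Heis}).

Take (E3) with $a=e_i$ and $b=f_j$, and move the factors that lie in $\mathfrak u$ to the left. We get
$$\sum_kE_{e_kf_j}E_{e_ie_k}+\sum_kE_{e_if_k}E_{f_kf_j}=\alpha'E_{e_if_j}$$
for a constant $\alpha'$. Applying $\ell_{n+1}$ gives
$$\ell_{n+1}\circ(E_{e_ie_j}+E_{f_if_j})=\alpha'\delta_{ij}\ell_{n+1}.$$
The center of the Lie algebra acts by zero, so $\alpha'=0$. Thus $\ell_{n+1}$ is invariant under the identity component of the group $\{\wt d_h\}$.

For $F=\R$ it remains to consider $h=\operatorname{diag}(1,\dots,1,-1)$. Then $d_h$ lies in $G_{2n}$ and preserves the subspace $\{(\zeta,0)\}$ and its measure. So $\ell_{n+1}$ is an eigenvector of $\wt d_h$, because $\ell_n$ is.

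\emph{The formula in part (3).} Put $\bar n:=\smat10x1$. Then $\bar n\oplus1=d_{\bar n}\,\mathsf x(0,-x)$ and $\smat1y01\oplus1=\mathsf y(y,0)$. By part (1) and (\ref{Heis}), the value of $\ell_{n+1}$ that occurs on the left hand side of the formula is
\begin{align*}
&|\det C|^{-1/2}\int\psi(-yC^{-1}\zeta)\,\ell_n\big((\wt C\oplus1)\,\cR\xi(C^{-1}\zeta,-x)\big)\,d\zeta\\
&\qquad=|\det C|^{1/2}\,\ell_n\big((\wt C\oplus1)\,\xi^\flat(x,y)\big).
\end{align*}
Multiplying by $|\det C|^{-(2n+1)/4}$ gives $\cB_{\xi^\flat(x,y)}(\wt C)$.\qed

\end{document}
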